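\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{coro}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pf}{\noindent{\bf Proof:} \ }
\newcommand{\epf}{\hfill$\square$\medskip}

\title{On the chaos of homoclinic tangles under incoherent forcing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study attracting networks of homoclinic and heteroclinic solutions of dissipative saddles, in any dimension. The forcing has magnitude $\mu$ and is either a white noise or a periodic signal with a diffusing phase. Under a non-degeneracy condition, which is automatic for additively forced second order equations, we determine the Lyapunov exponent on the scale $1/\ln\mu^{-1}$ in terms of Melnikov integrals. No small value of $\mu$ is excluded. It follows that (a) arbitrarily weak white noise makes every such network chaotic, (b) the Guckenheimer--Holmes cycle with weak additive noise has a positive exponent whenever the cycle is attracting, and (c) for a sinusoid of small linewidth there is an explicit boundary between positive and negative exponents, and Melnikov's criterion implies a positive exponent. For second order equations, (c) gives random strange attractors with SRB measures for all small $\mu$.
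\end{abstract}

\maketitle

\section{Introduction}

Suppose that an equation has a dissipative saddle with a homoclinic solution, and that it is forced with a small magnitude $\mu$. Melnikov's method tells when a homoclinic tangle is created, and the tangle contains a horseshoe. Neither fact decides whether typical solutions are chaotic. For periodic forcing, Wang and Oksasoglu \cite{WOk} showed that the answer never settles. As $\mu\to0$, tangles that attract almost nothing, tangles with periodic sinks and tangles with strange attractors succeed one another forever. In this paper we consider forcing that forgets its phase, however slowly. We prove that there is then one answer for all small $\mu$, and that it is given by a formula.

\smallskip

\noindent{\bf A. Description of results.} \ Let $\Gamma$ be a finite set of dissipative saddles in $\R^d$ together with their one-dimensional unstable manifolds. Assume that every branch of these manifolds ends at one of the saddles. The simplest example is a homoclinic figure-eight in the plane. The set $\Gamma$ is an attractor, and the unforced motion near it is not chaotic. We force the equation by white noises, or by signals ${\mathcal Q}(\omega t+\sigma B_t)$, where ${\mathcal Q}$ is periodic, $B$ is a Brownian motion and $\sigma>0$ is arbitrary.

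Along each connection $e$ of $\Gamma$, the Melnikov integral is a stationary process $W_e(t)$. Let $\beta_e$ be the unstable eigenvalue at the end of $e$, and let $\pi_e$ be the frequency with which $e$ is used. We prove that the Lyapunov exponent is
\begin{equation}\label{main}
\frac{\Lambda+o(1)}{\ln\mu^{-1}},\qquad
\Lambda=\frac{\sum_e\pi_e\chi_e}{\sum_e\pi_e/\beta_e},\qquad
\chi_e=\E\ln\left|1-\frac{W_e'}{\beta_eW_e}\right| .
\end{equation}
The frequencies are those of an explicit finite Markov chain. If they are not unique, the exponent is confined to the corresponding interval. See Theorems \ref{th1} and \ref{th2}, and Sect.~\ref{s2.3} for the non-degeneracy condition. There are three main consequences.

(a) For white noise, with Melnikov kernel $R$,
$$
\chi_e=\frac12\ln\left(1+\frac{\int (R')^2}{\beta_e^2\int R^2}\right)>0 .
$$
So the network is chaotic for all small $\mu$, whatever the strength of the dissipation (Theorem \ref{th3}).

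(b) For additive noise the conclusion holds in the whole space, if the basin of $\Gamma$ is dense and the equation is confining (Theorem \ref{th4}). This covers the Guckenheimer--Holmes cycle (Corollary \ref{GH}).

(c) For a sinusoid, let $\rho$ be the modulus of the mean of the classical Melnikov function, divided by its amplitude, and let $L=\omega/\beta_e$. In the limit of small $\sigma$, we have $\chi_e>0$ exactly when
$$
\rho<\frac{2+L^2}{2\sqrt{1+L^2}} .
$$
This region contains the region $\rho<1$ of Melnikov's criterion, where $\chi_e=\frac12\ln(1+L^2)$. We may even let $\sigma\to0$ with $\mu$, provided that $\sigma^2\ln\mu^{-1}\to\infty$ (Theorem \ref{th5}).

We make no claim for strictly periodic forcing, where sinks obstruct a statement of this kind. We also do not treat saddles that are not dissipative.

\smallskip

\noindent{\bf B. Method of study.} \ As in \cite{WOk}, we compose a map ${\mathcal M}$ along a connection with a map ${\mathcal N}$ past a saddle. To leading order, a solution that runs along $e$ at time $t$ runs along the next connection at time
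$$
t+\beta_e^{-1}\ln\mu^{-1}-\beta_e^{-1}\ln|W_e(t)| .
$$
Two nearby solutions differ mainly by a time lag, and the lag is multiplied by the derivative of this expression. This explains (\ref{main}).

We place the Poincar\'e sections at a distance from the saddles that is a small power of $\mu$. First order perturbation theory is then valid for ${\mathcal M}$, and the nonlinearity is negligible for ${\mathcal N}$. No linearization or non-resonance condition is needed.

The main obstacle to a lower bound is that a rare event may turn a tangent vector into a strongly contracted direction. We prove that, with high probability, one return turns {\it any} given vector back into a time lag. This gives an estimate over the time $(\ln\mu^{-1})^4$ that is uniform in the initial point and vector, and can therefore be repeated forever.

Section \ref{s2} introduces the equations, and Section \ref{s3} derives the return maps. Section \ref{s4} proves (\ref{main}) and treats white noise. Section \ref{s5} treats nearly periodic forcing.

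\smallskip

\noindent{\bf C. Remarks on history.} \ Return maps near periodically forced dissipative loops go back to Afraimovich and Shilnikov \cite{AS}. Strange attractors for positive measure sets of $\mu$ were obtained in \cite{WO} and \cite{WOk}. The figure-eight was studied in \cite{GSV}, and its one-dimensional limit at high frequency in \cite{TW}. The results of \cite{WO}, \cite{WOk} and \cite{TW} on sustained chaos all rest on parameter exclusion.

For random forcing, the Melnikov process was used by Frey and Simiu \cite{FS}, and Lu and Wang \cite{LW} constructed horseshoes for Brownian forcing. The passage of a weakly perturbed solution near a saddle was analyzed by Kifer \cite{K}, Stone and Holmes \cite{SH} and Bakhtin \cite{Ba}. The logarithmic return time and the limiting law of the itinerary for white noise are known from these works, and we do not claim them as new. To our knowledge, the sign of the Lyapunov exponent had not been determined for such networks.

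Positive exponents are known for oscillators with large shear \cite{CE}, and for Hamiltonian or weakly damped systems \cite{BG}, \cite{BBP}, \cite{Bx}. On the other hand, weak noise synchronizes a fixed generic limit cycle \cite{TT}. In (a), a fixed dissipative equation becomes chaotic under arbitrarily weak noise. The use of randomness to bring a tangent vector back into an expanding cone follows Blumenthal, Xue and Young \cite{BXY}.

\section{Equations and Canonical Forms}\label{s2}

\subsection{Equations of study}
Let $X$ be a $C^\infty$ vector field on $\R^d$, $d\ge2$, with flow $\varphi_t$. We assume that it has a finite set of equilibria, called the saddles, with the following properties.

\smallskip

{\bf (H1)} \ {\it (i) At each saddle $p$, the matrix $DX(p)$ has a simple eigenvalue $\beta_p>0$, and its other eigenvalues have real part less than $-\beta_p$.

(ii) Both branches of $W^u(p)$ converge to saddles.}

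\smallskip

The branches are called {\it connections}, and $\Gamma$ is the union of the saddles and connections. For a connection $e$ we fix a solution $\gamma_e(s)$ that runs along it. We write $\beta_e$ for the unstable eigenvalue of its terminal saddle. The basin ${\mathcal B}$ is the set of points whose solutions converge to $\Gamma$.

The forced equation is
\begin{equation}\label{eq}
\frac{dz}{dt}=X(z)+\mu\sum_{i=0}^mY_i(z)\,\zeta_i(t),\qquad \zeta_0\equiv1 ,
\end{equation}
where the $Y_i$ are $C^\infty$ vector fields. The term $Y_0$ unfolds the connections. The signals $\zeta_1,\dots,\zeta_m$ are built from independent Brownian motions $B^i$, and each is of one of two types.

\smallskip

(W) \ $\zeta_i=dB^i/dt$ is a white noise, in the sense of Stratonovich.

(P) \ $\zeta_i(t)={\mathcal Q}_i(\theta^i_t)$, where $\theta^i_t=\theta^i_0+\omega_it+\sigma_iB^i_t$ and $\sigma_i>0$. The function ${\mathcal Q}_i$ is real analytic, $2\pi$-periodic and not constant.

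\smallskip

We write $z_t$ for a solution of (\ref{eq}) and $v_t$ for a solution of its variational equation in $z$. Together with the phases $\theta^i_t$, they form a strong Markov process. Initial points are taken in a fixed compact subset of ${\mathcal B}$. Except in Theorem \ref{th4}, only a bounded region matters, so we modify the vector fields far away to have compact support.

\smallskip

\noindent{\bf Scales:} \ Let $\beta_0=\min_p\beta_p$. For a small constant $\kappa>0$ we put
$$
\ell=\ln\mu^{-1},\qquad S=\kappa\ell,\qquad \eps=\beta_0\kappa/10,\qquad \eta=\mu^{1-\eps}.
$$
Thus $e^{-\beta_0S}=\mu^{10\eps}$.

\smallskip

\noindent{\bf Notation:} \ The letters $K$ and $c$ denote positive constants independent of $\mu$ and of the initial point, vector and phases. In a factor $e^{KS}$ the constant is also independent of $\kappa$. We take $\kappa$ so small that $\eps<1/100$ and that all such factors below are at most $\mu^{-1/10}$.

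An event holds {\it with high probability} if its probability is at least $1-\mu^c$ for small $\mu$. All estimates are uniform in the initial data, so they can be restarted at stopping times. An intersection of $\ell^K$ events, each of high conditional probability, has high probability.

\subsection{A canonical form around a saddle}
Near a saddle $p$, choose smooth coordinates $(x,y)\in\R^{d-1}\times\R$ with $W^u_{loc}=\{x=0\}$ and $W^s_{loc}=\{y=0\}$. Write $\beta=\beta_p$. The unforced equation is $\dot x=A(x,y)x$, $\dot y=b(x,y)y$, with $b(0,0)=\beta$. Replace $y$ by
$$
y\,\exp\int_0^\infty\big(b(\varphi_s(x,0))-\beta\big)\,ds .
$$
This change is smooth, because the flow on $W^s_{loc}$ and all its derivatives decay exponentially. It makes $b(x,0)\equiv\beta$, so that
\begin{equation}\label{nf}
\dot x=A(x,y)x,\qquad \dot y=\beta y+y^2g(x,y).
\end{equation}
By (H1)(i), after a linear change of $x$ there is $\alpha>\beta$ such that the following holds in a small box $D_p=\{|x|\le\delta,\ |y|\le\delta\}$. For $0\le u\le1$, the images under $\varphi_u$ of a point $(x,y)\in D_p$ and of a vector $(v^x,v^y)$ satisfy
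\begin{equation}\label{loc}
\begin{aligned}
|x_u|&\le e^{-\alpha u}|x|, & y_u&=e^{\beta u}(1+O(y))\,y,\\
|v^x_u|&\le e^{-\alpha u}|v^x|+K|x||v^y|,\quad & v^y_u&=e^{\beta u}(1+O(y))\,v^y+O(y^2|v^x|).
\end{aligned}
\end{equation}
These estimates follow from (\ref{nf}) and its variational equation. We fix $\delta$ small, independently of $\mu$. The branches leaving $p$ are called positive and negative according to the sign of $y$.

\subsection{Melnikov integrals along a connection}\label{s2.3}
Let $e$ end at $p$, and write $\beta=\beta_e$ and $\gamma=\gamma_e$. Define a field of covectors $\psi$ along $W^s(p)$ by
$$
\psi=dy\ \text{ on }W^s_{loc},\qquad \psi(\varphi_sz)\,D\varphi_s(z)=e^{\beta s}\psi(z).
$$
The two requirements are consistent by (\ref{nf}). The kernel of $\psi$ is the tangent space of $W^s(p)$. Put $\psi_e(s)=e^{-\beta s}\psi(\gamma(s))$, and let $r_i=\psi(Y_i)$, a function on $W^s(p)$. For $w$ tangent to $W^s(p)$ at $\gamma(0)$, define
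$$
R_i(s)=e^{-\beta s}r_i(\gamma(s)),\qquad R_i^w(s)=e^{-\beta s}\,dr_i(D\varphi_sw).
$$
The $R_i$ are the usual Melnikov kernels. We assume:

\smallskip

{\bf (H2)} \ {\it (i) At each saddle $p$, some $Y_i(p)$ with $i\ge1$ is not tangent to $W^s(p)$.

(ii) For each $e$ and each $w\neq0$ as above, some $R_i^w$ with $i\ge1$ is not identically zero.}

\begin{lemma}\label{decay}
We have $|\psi_e(s)|+|R_i(s)|+|R_i'(s)|\le Ke^{-\beta_0|s|}$. For $w=X(\gamma(0))$ we have $R_i^w=R_i'+\beta R_i$. Under (H2)(i) there is $i\ge1$ for which neither $R_i$ nor $R_i'+\beta R_i$ vanishes identically. In particular, (H2)(i) implies (H2)(ii) when $d=2$.
\end{lemma}

\pf For large $s$ we have $\psi_e(s)=e^{-\beta s}dy$. Near the initial saddle, $\gamma$ lies on $\{x=0\}$ and $\psi_e$ annihilates $X$, hence the $y$-direction. Since $\psi_e(s)=\psi_e(s_1)D\varphi_{s_1-s}$, the estimate for $v^x$ in (\ref{loc}) gives $|\psi_e(s)|\le Ke^{\beta_0s}$ as $s\to-\infty$. The other bounds follow from $R_i=\psi_e(Y_i)$ and $R_i'=\psi_e(DY_i\,X-DX\,Y_i)$.

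The formula for $R_i^w$ is the derivative of $r_i(\gamma(s))=e^{\beta s}R_i(s)$. By (H2)(i), some $r_i(p)$ is nonzero, so $R_i\not\equiv0$. Being bounded, $R_i$ is not a multiple of $e^{-\beta s}$. \epf

Now take the signals to be stationary on the whole line, with independent uniform phases, and put
\begin{equation}\label{WU}
W_e=\sum_{i=0}^m\int_{\R}R_i\,\zeta_i\,ds,\qquad
U_e=\sum_{i=0}^m\int_{\R}\big(R_i+\beta^{-1}R_i'\big)\zeta_i\,ds .
\end{equation}
If $W_e(t)$ denotes the first integral with $\zeta_i(t+s)$ in place of $\zeta_i(s)$, then $U_e=W_e(0)-\beta^{-1}W_e'(0)$. We define
$$
\chi_e=\E\ln|U_e/W_e| .
$$
This is finite by Lemma \ref{small} below.

Let $\Pi$ be the Markov matrix on the connections that passes from $e$ to the positive or negative branch at its terminal saddle, with probabilities $\PP(W_e>0)$ and $\PP(W_e<0)$. For a probability vector $\pi$, put
$$
\Lambda(\pi)=\frac{\sum_e\pi_e\chi_e}{\sum_e\pi_e/\beta_e}.
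$$
Let $[\Lambda_-,\Lambda_+]$ be the range of $\Lambda(\pi)$ over the vectors with $\pi\Pi=\pi$. It is a single point if $\Pi$ is irreducible, or if all connections have the same $\chi_e$ and $\beta_e$.

\subsection{Technical estimates}

\begin{lemma}\label{exp}
Let $t\ge1$ and $|v_0|=1$. Put $\bar z_s=\varphi_sz_0$ and $\bar v_s=D\varphi_s(z_0)v_0$.

(i) $\E\sup_{s\le t}(|z_s-\bar z_s|+|v_s-\bar v_s|)^4\le\mu^4e^{Kt}$, and $\E\sup_{s\le t}\ln^2|v_s|\le Kt^2$.

(ii) Let $f$ be smooth with compact support, and let $f_s=f\circ\varphi_{t-s}$. Up to errors of $L^2$ norm at most $\mu^2e^{Kt}$,
\begin{align*}
f(z_t)&=f_0(z_0)+\mu\sum_i\int_0^t(Y_if_s)(\bar z_s)\,\zeta_i(s)\,ds,\\
df(z_t)v_t&=df_0(z_0)v_0+\mu\sum_i\int_0^td(Y_if_s)(\bar z_s)\bar v_s\;\zeta_i(s)\,ds .
\end{align*}
\end{lemma}

\pf The first bound in (i) follows from the Burkholder and Gronwall inequalities. The second holds because $\ln|v_s|$ has bounded drift and diffusion coefficients.

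For (ii), note that $\partial_sf_s=-Xf_s$. By the chain rule, both identities are exact if $(\bar z_s,\bar v_s)$ is replaced by $(z_s,v_s)$. The derivatives of $f_s$ of order at most three are bounded by $e^{Kt}$. Hence the It\^o corrections are of size $\mu^2e^{Kt}$. By (i), so is the effect of replacing $(z_s,v_s)$ by $(\bar z_s,\bar v_s)$ in the It\^o and ordinary integrals. \epf

Apply (i) with $t=1$ and use Chebyshev's inequality. With high probability, for all integers $0\le n\le\ell^5$ and all $u\in[0,1]$,
\begin{equation}\label{step}
|z_{n+u}-\varphi_uz_n|\le\eta,\qquad |v_{n+u}-D\varphi_u(z_n)v_n|\le\eta|v_n| .
\end{equation}
On this event, forced solutions obey (\ref{loc}) on each unit step, with additional errors $O(\eta)$ for the point and $O(\eta|v_n|)$ for the vector.

\begin{lemma}\label{small}
Let $k_1,\dots,k_m$ be continuous on $[0,t]$. Suppose that some $|k_i|$ is at least $c_0$ on an interval $[s_0,s_0+c_0]\subset[1,t]$. Then, for all $h\in\R$ and $r>0$,
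$$
\PP\Big(\Big|h+\sum_{j=1}^m\int_0^tk_j\zeta_j\,ds\Big|\le r\Big)\le Kr^c ,
$$
where $K$ and $c$ depend only on $c_0$ and the signals. If $\zeta_i$ is of type (P) and $\sigma_i\le1$, the bound is $K\sigma_i^{-1}r^c$ with $K,c$ independent of $\sigma_i$. The same holds for stationary signals on $\R$, with any $s_0$ and exponentially decaying kernels.
\end{lemma}

\pf Condition on all signals but $\zeta_i$, and drop the index $i$. For white noise the integral is Gaussian with variance at least $c_0^3$.

For type (P), let $r$ be small and $u=r^{1/2}$. Let $H\ge0$ be the tent function supported on $J=[s_0,s_0+u]$ with $\int(H')^2=1$. Then $H\le u^{1/2}/2$ and $\int H=u^{3/2}/4$. The variable $Z=\int H'dB$ is standard normal, and it is independent of $\tilde\theta=\theta-\sigma ZH$. Given $\tilde\theta$, the integral is a function $I(Z)$ with
$$
I'(Z)=\sigma\int_JkH\,{\mathcal Q}'(\tilde\theta_s+\sigma ZH)\,ds .
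$$
Consider the event
$$
|{\mathcal Q}'(\tilde\theta_{s_0})|\ge u^{1/4},\qquad \sup_J|\tilde\theta_s-\tilde\theta_{s_0}|\le u^{1/3}.
$$
The zeros of ${\mathcal Q}'$ have finite order. Modulo $2\pi$, the variable $\tilde\theta_{s_0}=\theta_{s_0}$ has density at most $K\max(1,\sigma^{-1})$. So the event fails with probability at most $K\max(1,\sigma^{-1})u^c$.

On this event, for $|Z|\le u^{-1/6}$, the factor ${\mathcal Q}'$ in the integral has constant sign and modulus at least $u^{1/4}/2$. Hence $|I'|\ge K^{-1}\sigma u^{7/4}$ there. The conditional probability in question is therefore at most $K\sigma^{-1}ru^{-7/4}+\PP(|Z|>u^{-1/6})$. Since $ru^{-7/4}=r^{1/8}$, the lemma follows. \epf

Let $W_e^S$ and $U_e^S$ be the integrals (\ref{WU}), taken over $[-S,S]$ and with $\zeta_i(S+s)$ in place of $\zeta_i(s)$. They depend on the signals during $[0,2S]$, started from given phases.

\begin{lemma}\label{mix}
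Uniformly in the initial phases:

(i) with high probability, $|W_e^S|$ and $|U_e^S|$ lie in $[\mu^\eps,\mu^{-\eps}]$;

(ii) $\E\ln^2|W^S_e|+\E\ln^2|U^S_e|\le K$;

(iii) as $\mu\to0$, $\E\ln|U^S_e/W^S_e|\to\chi_e$ and $\PP(W_e^S>0)\to\PP(W_e>0)$.
\end{lemma}

\pf Both variables are bounded in $L^2$ by Lemma \ref{decay}, and Lemma \ref{small} applies to both. This gives (i) and (ii).

At time $S/2$ the phases have joint density $1+o(1)$ with respect to the uniform law. The parts of the integrals with $s<-S/2$ or $s>S$ tend to zero in $L^2$. So $(W^S_e,U^S_e)$ converges in law to $(W_e,U_e)$. The limits have no atom at zero, and the logarithms are uniformly integrable by (ii). This gives (iii). \epf

\section{Derivation of Return Maps}\label{s3}

\subsection{Poincar\'e sections}
Let $e$ start at $p$, and put $y_e=y(\gamma_e(-S))$. By (\ref{nf}), $|y_e|$ is within a constant factor of $e^{-\beta_pS}$. We define
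$$
\Sigma_e=\{(x,y)\in D_p:\ y=y_e,\ |x|\le\mu^{1-2\eps}\}.
$$
A nonzero vector $v$ at a point of $\Sigma_e$ is {\it aligned} if $|v^x|\le\mu^{1-2\eps}|v^y|$. Its {\it lag} is the number
$$
\langle v\rangle=\frac{v^y}{\beta_py_e+y_e^2\,g(0,y_e)} .
$$
Thus an aligned vector satisfies $v=\langle v\rangle\big(X(\gamma_e(-S))+O(\mu^{1-2\eps})\big)$.

\subsection{The return map ${\mathcal F}={\mathcal N}\circ{\mathcal M}$}
Fix a connection $e$. Write $\beta=\beta_e$, $\gamma=\gamma_e$, $W=W_e^S$ and $U=U_e^S$. The coordinates $(x,y)$ now refer to the terminal saddle of $e$.

\medskip

\noindent{\bf A. The map ${\mathcal M}$ along a connection.} \ This is the time $2S$ map of (\ref{eq}), restricted to $\Sigma_e$.

\begin{prop}\label{M}
Let $z_0\in\Sigma_e$ and $v_0\ne0$. With high probability, $z_{2S}=(x,y)$ and $v_{2S}=(v^x,v^y)$ satisfy $|x|\le\delta/2$ and

(i) $y=\mu e^{\beta S}\,W\,(1+O(\mu^{7\eps}))$;

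(ii) $v^y\ne0$ and $|v^x|\le K\mu^{-1-\eps}e^{-\beta S}|v^y|$;

(iii) if $v_0$ is aligned, then $v^y=\langle v_0\rangle\,\beta\mu e^{\beta S}\,U\,(1+O(\mu^{7\eps}))$.
\end{prop}

\pf By Lemma \ref{exp}(i), $z_{2S}$ is within $\mu^{3/4}$ of $\gamma(S)$ with high probability. This gives the bound on $x$.

Extend $y$ to a smooth function of compact support. For $|s|\le S$, put
$$
H_s=e^{-\beta S}\,y\circ\varphi_{S-s}.
$$
On the stable manifold near $\gamma(s)$ we have $H_s=0$ and $dH_s=e^{-\beta s}\psi$. Hence $Y_iH_s=e^{-\beta s}r_i$ there. Let $\bar v(s)=D\varphi_{s+S}(\gamma(-S))v_0$, and suppose that $|v_0|\le e^{KS}$.

We apply Lemma \ref{exp}(ii), and then replace $z_0$ by $\gamma(-S)$ in the integrands. This changes them by at most $\mu^{1-2\eps}e^{KS}$. With high probability we obtain
\begin{align}
e^{-\beta S}y&=H_{-S}(z_0)+\mu W+O(\mu^{3/2}),\label{My}\\
e^{-\beta S}v^y&=dH_{-S}(z_0)v_0+\mu\sum_i\int_{-S}^Sk_i(s)\,\zeta_i(S+s)\,ds+O(\mu^{3/2}),\label{Mv}
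\end{align}
where $k_i(s)=d(Y_iH_s)(\gamma(s))\,\bar v(s)$.

(i) By Taylor's formula and Lemma \ref{decay},
\begin{equation}\label{H0}
|H_{-S}(z_0)|\le K|\psi_e(-S)|\,\mu^{1-2\eps}+\mu^{3/2}\le K\mu^{1+8\eps}.
\end{equation}
Now use (\ref{My}) and Lemma \ref{mix}(i).

(ii) Scale $v_0$ so that $|\bar v(0)|=1$. Along $\gamma$, for large $s$, we have $y=0$ and $|x|\le Ke^{-\alpha s}$, while $|\bar v^y(s)|\le Ke^{\beta s}$. Since $\alpha>\beta$, (\ref{loc}) shows that $\bar v^x(s)$ stays bounded. By Lemma \ref{exp}(i), $|v^x|\le K$ with high probability. It remains to prove that, with high probability,
\begin{equation}\label{low}
e^{-\beta S}|v^y|\ge\mu^{1+\eps}.
\end{equation}
The first term on the right of (\ref{Mv}) is $\psi_e(0)\bar v(0)+O(\mu^{3/4})$. The other terms are $O(\mu^{3/4})$ with high probability. So (\ref{low}) holds if $|\psi_e(0)\bar v(0)|\ge\mu^{1/2}$.

Otherwise $\bar v(0)$ is within $K\mu^{1/2}$ of a unit vector $w$ tangent to the stable manifold. Then
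$$
k_i=R_i^w+O(\mu^{1/2}e^{KS})=R_i^w+o(1).
$$
By (H2)(ii) and the compactness of the set of such $w$, some $|k_i|$ with $i\ge1$ is at least $c_0$ on an interval of length $c_0$. Here $c_0>0$ is fixed, and the interval lies in a fixed bounded set. The first term of (\ref{Mv}) and the term $i=0$ are not random. So Lemma \ref{small}, with $r=2\mu^\eps$, gives (\ref{low}).

(iii) Scale $v_0$ so that $\langle v_0\rangle=1$. Then $\bar v(s)=X(\gamma(s))+O(\mu^{1-2\eps}e^{KS})$. By Lemma \ref{decay}, the sum in (\ref{Mv}) is $\beta U+O(\mu^{1/2})$ with high probability.

For the first term, write $v_0=X(z_0)+w'$ with $|w'|\le K\mu^{1-2\eps}$. By (\ref{nf}),
$$
|dH_{-S}(z_0)X(z_0)|=e^{-\beta S}|(Xy)(\varphi_{2S}z_0)|\le K|H_{-S}(z_0)| .
$$
Also $|dH_{-S}(z_0)|\le|\psi_e(-S)|+\mu^{3/4}\le K\mu^{10\eps}$. Together with (\ref{H0}), these bounds show that the first term is $O(\mu^{1+8\eps})$. Lemma \ref{mix}(i) completes the proof. \epf

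\noindent{\bf B. The map ${\mathcal N}$ past a saddle.} \ We reset the time to zero, and write $q_t=|v^x_t|/|v^y_t|$.

\begin{prop}\label{N}
Suppose that
$$
|x_0|\le\frac\delta2,\qquad \frac12\mu^{1+\eps}\le e^{-\beta S}|y_0|\le2\mu^{1-\eps},\qquad q_0\le K\mu^{-1-\eps}e^{-\beta S}.
$$
Let $e'$ be the branch with the sign of $y_0$. On the event (\ref{step}), the solution reaches $\Sigma_{e'}$ at a time $t_*$ with an aligned vector, and
$$
e^{\beta t_*}=\frac{y_{e'}}{y_0}(1+o(1)),\qquad \langle v_{t_*}\rangle=\frac{v_0^y}{\beta y_0}\,(1+O(\mu^{7\eps})).
$$
\end{prop}

\pf Since $e^{-\beta S}\le\mu^{10\eps}$, the four numbers
$$
|y_{e'}|,\qquad \eta/|y_0|,\qquad \eta q_0,\qquad y_0^2q_0
$$
are $O(\mu^{8\eps})$. Let $t_*$ be the first time at which $y=y_{e'}$.

Before $t_*$, each unit step multiplies $y$ by $e^\beta(1+O(|y_n|+\eta/|y_n|))$. So $|y_n|$ increases geometrically, and the relative errors sum to $O(|y_{e'}|+\eta/|y_0|)$. Thus $t_*\le K\ell$, and for $t\le t_*$,
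\begin{equation}\label{Nxy}
y_t=e^{\beta t}y_0(1+O(\mu^{8\eps})),\qquad |x_t|\le K(e^{-\alpha t}+\eta).
\end{equation}
For the vector, (\ref{loc}) and (\ref{step}) give
\begin{align*}
v^y_{n+u}&=e^{\beta u}v^y_n\,\big(1+O(|y_n|+\eta+(y_n^2+\eta)q_n)\big),\\
|v^x_{n+u}|&\le(e^{-\alpha u}+K\eta)|v^x_n|+K(e^{-\alpha n}+\eta)|v^y_n| .
\end{align*}
Assume that $(y_j^2+\eta)q_j\le\mu^{7\eps}$ for all integers $j<t$. Then
$$
q_{j+1}\le(1+K\mu^{7\eps})e^{-(\alpha+\beta)}q_j+K(e^{-\alpha j}+\eta),
$$
and the same holds with the obvious change for an incomplete step. Since $t\le K\ell$, summation gives
\begin{equation}\label{Nq}
q_t\le K\big(e^{-(\alpha+\beta)t}q_0+e^{-\alpha t}+\eta\big).
\end{equation}
Using (\ref{Nxy}) and $\alpha>\beta$, we find
$$
(y_t^2+\eta)q_t\le K(y_0^2q_0+\eta q_0+y_{e'}^2+\eta)\le K\mu^{8\eps}.
$$
By induction, the assumption holds up to $t_*$. The relative errors in $v^y$ then sum to $O(\ell\mu^{8\eps})$, so that $v^y_t=e^{\beta t}v_0^y(1+O(\mu^{7\eps}))$. With (\ref{Nxy}), this gives the two stated formulas.

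Finally,
$$
e^{-\beta t_*}\le K\mu^{1-\eps}e^{2\beta S},\qquad e^{-\beta t_*}q_0\le K\mu^{-2\eps}e^{\beta S}.
$$
Because $\alpha/\beta>1$, it follows that $e^{-\alpha t_*}(1+e^{-\beta t_*}q_0)\le\mu$ if $\kappa$ is small. So $|x_{t_*}|$ and $q_{t_*}$ are at most $K\eta$, by (\ref{Nxy}) and (\ref{Nq}). The point lies in $\Sigma_{e'}$ and the vector is aligned. \epf

\noindent{\bf C. The return map.}

\begin{prop}\label{F}
Let $z_0\in\Sigma_e$ and $v_0\neq0$. Let $e'$ be the branch at the end of $e$ with the sign of $W$. With high probability the following holds. We have $|\ln|W||\le\eps\ell$, and the first visit to $\Sigma_{e'}$ after time $2S$ occurs at a time
\begin{equation}\label{Ft}
\tau=\beta^{-1}(\ell-\ln|W|)+O(1).
\end{equation}
The vector $v_\tau$ is aligned. If $v_0$ is aligned, then
\begin{equation}\label{Fv}
\langle v_\tau\rangle=\langle v_0\rangle\,\frac UW\,(1+O(\mu^{7\eps})).
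\end{equation}
\end{prop}

\pf By Lemma \ref{mix}(i), the conclusion of Proposition \ref{M} is the hypothesis of Proposition \ref{N}. We have $\tau=2S+t_*$ and $\ln|y_{e'}|=-\beta S+O(1)$. The terms in $S$ cancel, which gives (\ref{Ft}). Formula (\ref{Fv}) follows from parts (i) and (iii) of Proposition \ref{M}. \epf

\subsection{Reaching the sections}

\begin{lemma}\label{reach}
Let $z_0$ lie in a fixed compact subset of ${\mathcal B}$. With high probability, the solution reaches $\bigcup_e\Sigma_e$ before time $\ell^2$.
\end{lemma}

\pf We restart (\ref{step}) at each stage of the argument.

\smallskip

\noindent{\it Step 1. Contraction in a box.} \ Let the solution start in $D_p$ with $|x_0|\le\delta/2$. As $\delta$ is small, there is $\beta'\in(\beta,\alpha)$ such that, while it stays in $D_p$,
$$
|x_t|\le e^{-\alpha t}|x_0|+K\eta,\qquad |y_t|\le Ke^{\beta't}(|y_0|+\eta).
$$
So it can leave only through $|y|=\delta$. Let $\vartheta>1$ be the least value of $\alpha/\beta'$ over the saddles. Whenever $|y_t|=h$ in the box, we have
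\begin{equation}\label{contr}
|x_t|\le K\big((|y_0|+\eta)/h\big)^{\vartheta}+K\eta .
\end{equation}

\noindent{\it Step 2. Exit from a box.} \ With high probability the solution leaves $D_p$ within time $K\ell$. If $|y_0|\ge\mu^{1-2\eps}$, this holds because each step multiplies $|y|$ by at least $e^{\beta/2}$.

If $|y_0|<\mu^{1-2\eps}$, the unforced solution stays $\mu^{1/2}$-close to $W^s_{loc}$ up to time $S$. Apply Lemma \ref{exp}(ii) with $f=y$ and $t=S$. After division by $\mu e^{\beta S}$, the kernels are
$$
e^{-\beta s}dy(Y_i)(\varphi_sz_0)+o(1).
$$
By (H2)(i), one of them with $i\ge1$ is bounded away from zero on $[1,2]$. Lemma \ref{small} gives $|y_S|\ge\mu^{1+\eps}e^{\beta S}\ge\mu^{1-2\eps}$ with high probability. We are then in the first case.

\smallskip

\noindent{\it Step 3. Iteration.} \ Fix a small $r>0$. By the definition of ${\mathcal B}$ and compactness, after a bounded time the solution is in some box, with $|x|\le\delta/2$ and $\min(|x|,|y|)\le r$. By Steps 1 and 2, it leaves this box with $|x|\le Kr$.

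Suppose that it leaves the $n$-th box with $|x|=d_n$. It follows a connection for a bounded time and enters the next box with $|x|\le\delta/2$ and $|y|\le K(d_n+\eta)$. By (\ref{contr}),
$$
d_{n+1}\le K(d_n+\eta)^\vartheta+K\eta .
$$
If $r$ is small, then $d_n\le K\eta$ after $O(\ln\ell)$ boxes. In the next box, the solution meets one of the two levels $y=y_e$. There (\ref{contr}) gives
$$
|x|\le K(\eta e^{\beta S})^\vartheta+K\eta\le\mu^{1-2\eps},
$$
provided that $\kappa$ is small. The total time is $O(\ell\ln\ell)$. \epf

With $\eta=0$, Steps 1 and 3 give the classical fact that $\Gamma$ is asymptotically stable. So $\Gamma$ has a {\it trapping region}: a compact neighborhood ${\mathcal U}\subset{\mathcal B}$ with smooth boundary, on which $X$ points strictly inward.

\section{Dynamics of Homoclinic Tangles: The Lyapunov Exponent}\label{s4}

\subsection{The asymptotic formula}
From now on, $T=\ell^4$.

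\begin{theorem}[{\bf Growth of every tangent vector}]\label{th1}
Assume (H1) and (H2), and fix a compact subset of ${\mathcal B}$. For every $z_0$ in this set, every unit vector $v_0$ and all initial phases, there is an event $G$ of high probability such that
$$
\E\left[{\bf 1}_G\ {\rm dist}\Big(\frac{\ell}{T}\ln|v_T|,\ [\Lambda_-,\Lambda_+]\Big)\right]\longrightarrow0\qquad(\mu\to0).
$$
The convergence is uniform in the initial data. On $G$, the solution stays in a fixed compact set up to time $T$.
\end{theorem}

\pf Let $\tau_0$ be the first time at which the solution is in a section $\Sigma_{e_0}$. If this does not happen by time $\ell^2$, put $\tau_0=\ell^2$ and choose $e_0$ arbitrarily.

Given $\tau_n$ and $e_n$, let $W_n$ and $U_n$ be the integrals $W^S_{e_n}$ and $U^S_{e_n}$ formed from the signals on $[\tau_n,\tau_n+2S]$. Let $e_{n+1}$ be the branch at the end of $e_n$ with the sign of $W_n$. Let $\tau_{n+1}$ be the first time after $\tau_n+2S$ at which the solution is in $\Sigma_{e_{n+1}}$, or $\tau_n+\ell^2$ if this is earlier. These objects are defined almost surely, and the $\tau_n$ are stopping times.

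Put $N=\lceil2\ell^3\max_p\beta_p\rceil$. Let $G$ be the event that (\ref{step}) holds, that the conclusion of Lemma \ref{reach} holds, and that the conclusion of Proposition \ref{F} holds for each of the first $N$ returns. We include in $G$ the events used in their proofs, which keep the solution in a fixed compact set. The event $G$ has high probability.

On $G$, each return takes a time between $\ell/(2\max\beta_p)$ and $K\ell$. So the last index $k$ with $\tau_k\le T$ satisfies $N/K\le k\le N$. The vector is aligned at $\tau_1,\dots,\tau_k$, and at these times $\ln|v|=\ln|\langle v\rangle|+O(\ell)$. By (\ref{step}), $\ln|v_t|$ changes by $O(\ell^2)$ on $[0,\tau_1]$ and on $[\tau_k,T]$. Therefore (\ref{Fv}) and (\ref{Ft}) give
\begin{equation}\label{sums}
\ln|v_T|=\sum_{n=1}^{k-1}\ln\left|\frac{U_n}{W_n}\right|+O(\ell^2),\qquad
T=\sum_{n=0}^{k-1}\frac{\ell-\ln|W_n|}{\beta_{e_n}}+O(N).
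\end{equation}

We now use Lemma \ref{mix}. Given the past at time $\tau_n$, the mean of $\ln|U_n/W_n|$ is $\chi_{e_n}+o(1)$, and the law of $e_{n+1}$ is $\Pi(e_n,\cdot)+o(1)$. Subtract the conditional means from $\ln|U_n/W_n|$ and from ${\bf 1}(e_{n+1}=e)$. The results are martingale differences, bounded in $L^2$. By Doob's inequality, their largest partial sums for $n\le N$ are $O(N^{1/2})$ in $L^2$. Also $\sum_{n\le N}|\ln|W_n||$ is $O(N)$ in $L^1$.

Let $\hat\pi$ be the empirical distribution of $e_0,\dots,e_{k-1}$. From (\ref{sums}) we obtain, with errors that tend to zero in $L^1(G)$,
$$
\frac{\ln|v_T|}{k}=\sum_e\hat\pi_e\chi_e+o(1),\qquad
\frac{T}{\ell k}=\sum_e\frac{\hat\pi_e}{\beta_e}+o(1),\qquad
\hat\pi\Pi=\hat\pi+o(1).
$$
The ratio $T/(\ell k)$ is bounded above and below on $G$. So $(\ell/T)\ln|v_T|=\Lambda(\hat\pi)+o(1)$ in $L^1(G)$. By compactness of the simplex, a vector that is almost fixed by $\Pi$ is close to a fixed one. Since $\Lambda(\cdot)$ is continuous, the theorem follows. \epf

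We say that the forcing is {\it confined} to a trapping region ${\mathcal U}$ if the fields $Y_i$ that multiply white noises vanish near $\partial{\mathcal U}$. This is no restriction when all signals are of type (P). For confined forcing and small $\mu$, solutions cannot leave ${\mathcal U}$.

\begin{theorem}[{\bf The Lyapunov exponent}]\label{th2}
Assume (H1) and (H2), and let the forcing be confined to ${\mathcal U}$.

(a) For all small $\mu$, every $z_0\in{\mathcal U}$ and every $v_0\ne0$, almost surely
$$
\frac{\Lambda_--o(1)}{\ln\mu^{-1}}\le\liminf_{t\to\infty}\frac{\ln|v_t|}{t}\le\limsup_{t\to\infty}\frac{\ln|v_t|}{t}\le\frac{\Lambda_++o(1)}{\ln\mu^{-1}} .
$$
Here $o(1)$ is independent of the initial data and tends to zero with $\mu$.

(b) If $\Lambda_->0$, then for each small $\mu$ there is $\delta_\mu>0$ with the following property. Two solutions with distinct initial points in ${\mathcal U}$ and the same forcing almost surely satisfy $\limsup_{t\to\infty}|z_t-z_t'|\ge\delta_\mu$.
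\end{theorem}

\pf (a) Let $\Delta_j$ be the increment of $\ln|v_t|$ over $[jT,(j+1)T]$. By Lemma \ref{exp}(i), its conditional second moment is at most $KT^2$. Apply Theorem \ref{th1} at time $jT$. By the Cauchy--Schwarz inequality, the complement of $G$ contributes at most $KT\mu^{c/2}=o(T/\ell)$ to the conditional mean of $\Delta_j$. So this mean lies in
$$
(T/\ell)\,[\Lambda_--o(1),\ \Lambda_++o(1)].
$$
The strong law for martingales proves (a) along the times $jT$. Lemma \ref{exp}(i) and the Borel--Cantelli lemma control the times in between.

(b) Fix $\mu$, and let $v_0=(z_0'-z_0)/|z_0'-z_0|$. As $|z_0'-z_0|\to0$, the difference between $v_T$ and $(z_T'-z_T)/|z_0'-z_0|$ tends to zero in $L^2$, uniformly in the initial data. Both vectors solve linear equations with bounded coefficients, so the logarithms of their norms have second moments at most $KT^2$.

Hence there is $\delta_\mu>0$ such that the increment of $\ln|z_t-z_t'|$ over $[jT,(j+1)T]$ has conditional mean at least $\Lambda_-T/(2\ell)$ whenever the distance at time $jT$ is below $\delta_\mu$. If the distance were eventually below $\delta_\mu$, the strong law would make its logarithm tend to $+\infty$. This is impossible. \epf

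\subsection{White noise}

\begin{theorem}[{\bf Chaos under weak white noise}]\label{th3}
Assume (H1) and (H2). Let all signals be white noises, and let $Y_0=0$. Then, for every connection $e$,
\begin{equation}\label{white}
\chi_e=\frac12\ln\left(1+\frac{\sum_i\int(R_i')^2}{\beta_e^2\sum_i\int R_i^2}\right)>0 .
\end{equation}
In particular, $\Lambda_->0$.
\end{theorem}

\pf The variables $W_e$ and $U_e$ are centered Gaussian. So $\chi_e$ is half the logarithm of the ratio of their variances. Since $\int R_iR_i'=0$, these variances are $\sum\int R_i^2$ and $\sum\int R_i^2+\beta_e^{-2}\sum\int(R_i')^2$. By Lemma \ref{decay}, some $R_i$ is nonzero and decays at infinity, so it is not constant. \epf

\noindent{\bf Remark:} \ For a second order equation $\ddot q+f(q)\dot q+g(q)=\mu\zeta$, condition (H2) always holds. Indeed, the velocity direction is never an eigendirection at a saddle, and Lemma \ref{decay} applies. Along a connection $q(s)$, the kernel is a nonzero multiple of
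$$
\dot q(s)\exp\int_0^sf(q(u))\,du .
$$

\medskip

Additive noise on the whole space is not confined. It is covered by the next theorem.

\begin{theorem}[{\bf Additive noise in the whole space}]\label{th4}
Let $X$ be a polynomial vector field with $X(z)\cdot z\le K_0-|z|^2$ for some $K_0>0$. Consider
$$
dz=X(z)\,dt+\mu\,dB,
$$
where $B$ is a Brownian motion in $\R^d$. Assume (H1) and (H2)(ii), and suppose that ${\mathcal B}$ is dense. Let $\lambda(\mu)$ be the top Lyapunov exponent for the unique stationary measure $\nu_\mu$. Then
$$
{\rm dist}\big(\lambda(\mu)\ln\mu^{-1},\ [\Lambda_-,\Lambda_+]\big)\to0\qquad(\mu\to0).
$$
In particular, $\lambda(\mu)>0$ for all small $\mu$.
\end{theorem}

\pf Condition (H2)(i) holds because the noise acts in all directions. Fix a trapping region ${\mathcal U}$. In Appendix \ref{app} we prove that
\begin{equation}\label{conc}
\nu_\mu(\R^d\setminus{\mathcal U})\le e^{-c/\mu^2},\qquad \int\|DX\|^2\,d\nu_\mu\le K .
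\end{equation}
Start the process with law $\nu_\mu$, and let $J_t$ be the derivative of the solution map. By the subadditive ergodic theorem,
$$
\lambda(\mu)=\lim_{t\to\infty}t^{-1}\E\ln\|J_t\|=\inf_{t>0}t^{-1}\E\ln\|J_t\| .
$$
Over a time interval, $\ln|v_t|$ changes by at most $\int\|DX(z_s)\|ds$. By (\ref{conc}), an event of probability $\mu^c$ contributes at most $KT\mu^{c/2}$ to the mean change over an interval of length $T$. We may therefore discard the event that such an interval starts outside ${\mathcal U}$, and the complement of $G$. On $G$, the solution is that of the equation with compactly supported coefficients, so Theorem \ref{th1} applies.

It follows that each interval $[jT,(j+1)T]$ adds at least $(\Lambda_--o(1))T/\ell$ to $\E\ln|v_t|$. This gives the lower bound. For the upper bound, $\ln\|J_T\|$ exceeds the largest of the numbers $\ln|J_Tv_0|$, with $v_0$ in the standard basis, by at most a constant. Apply Theorem \ref{th1} to each of these $d$ vectors. Positivity follows from Theorem \ref{th3}. \epf

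\begin{coro}\label{GH}
Let $0<b<1$ and $a+b>2$. For all small $\mu$, the Guckenheimer--Holmes system \cite{GH} with additive noise,
$$
dz_i=z_i\,(1-z_i^2-az_{i+1}^2-bz_{i+2}^2)\,dt+\mu\,dB^i\qquad(i\in{\mathbb Z}/3{\mathbb Z}),
$$
has a positive Lyapunov exponent. More precisely, let $F=1-az_1^2-bz_2^2$, let $\gamma$ be the connection from $(1,0,0)$ to $(0,1,0)$, and let $R(s)=\exp(-\int_0^sF(\gamma(u))\,du)$. Then
$$
\lim_{\mu\to0}\lambda(\mu)\ln\mu^{-1}=\frac{1-b}2\,\ln\left(1+\frac{\int(R')^2}{(1-b)^2\int R^2}\right).
$$
\end{coro}

\pf The six saddles on the axes have eigenvalues $1-b$, $1-a$ and $-2$. They are joined by twelve connections in the coordinate planes, so (H1) holds. In the variables $u_i=z_i^2$, the unforced equation is the May--Leonard system. All its interior solutions off the diagonal converge to the heteroclinic cycle \cite[Section 5.5]{HS}. So ${\mathcal B}$ is dense. The bound on $X(z)\cdot z$ is clear.

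All connections are related by symmetries, so we check (H2)(ii) for $\gamma$. Near $\gamma$ the stable manifold is the plane $z_3=0$, and $\psi=r_3\,dz_3$ with $r_3\ne0$. The invariance of $\psi$ gives $X\ln|r_3|=1-b-F$. Hence $R_1=R_2=0$, and $R_3$ is a multiple of $R$.

Suppose that $R_3^w\equiv0$ for some $w\neq0$, and put $w(s)=D\varphi_sw$. Then $d\ln|r_3|$ annihilates $w(s)$. Differentiating twice in $s$, we see that $dF$ and $d(XF)$ also annihilate $w(s)$. So $dF\wedge d(XF)=0$ along $\gamma$, as a form on the plane. We have
$$
XF=-2\big(au_1+bu_2-au_1^2-bu_2^2-(a^2+b^2)u_1u_2\big),
$$
so the condition reads
$$
au_1(a^2+b^2-2b)=bu_2(a^2+b^2-2a).
$$
At the two ends of $\gamma$, this gives $2b=a^2+b^2=2a$, which is false. Theorems \ref{th3} and \ref{th4} now apply. \epf

\section{Homoclinic Tangles for Nearly Periodic Forcing}\label{s5}

In this section $m=1$ and $\zeta_1={\mathcal Q}(\theta_0+\omega t+\sigma B_t)$, with $\omega>0$. The classical Melnikov function of the connection $e$ is
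$$
\Phi_e(\theta)=\int_\R R_0(s)\,ds+\int_\R R_1(s)\,{\mathcal Q}(\theta+\omega s)\,ds .
$$
Put $L_e=\omega/\beta_e$. For $\sigma=0$, an integration by parts in (\ref{WU}) gives $W_e=\Phi_e(\theta_0)$ and $U_e=(\Phi_e-L_e\Phi_e')(\theta_0)$. Let $\chi_e^0$ and $\Pi^0$ be the corresponding values of $\chi_e$ and $\Pi$. Thus
$$
\chi_e^0=\frac1{2\pi}\int_0^{2\pi}\ln\left|1-L_e\frac{\Phi_e'}{\Phi_e}\right|d\theta .
$$
This is the mean logarithmic derivative of the one-dimensional map of \cite{WOk}.

\begin{theorem}[{\bf Small linewidth}]\label{th5}
Assume (H1) and (H2), and suppose that no $\Phi_e$ vanishes identically.

(a) As $\sigma\to0$, we have $\chi_e\to\chi_e^0$ and $\Pi\to\Pi^0$.

(b) Let $\sigma$ depend on $\mu$, with $\sigma\to0$ and $\sigma^2\ln\mu^{-1}\to\infty$. Then Theorems \ref{th1} and \ref{th2} hold, with $\Lambda_\pm$ computed from $\chi_e^0$ and $\Pi^0$.

(c) Let ${\mathcal Q}=\cos$, and suppose that $\hat R=\int R_1(s)e^{i\omega s}ds\ne0$. Put $\rho_e=|\int R_0|/|\hat R|$. Then $\chi_e^0=\frac12\ln(1+L_e^2)$ for $\rho_e\le1$. In general, $\chi_e^0$ has the sign of
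$$
\frac{2+L_e^2}{2\sqrt{1+L_e^2}}-\rho_e .
$$
\end{theorem}

\pf (a) Given the Brownian path, $W_e$ is an analytic function $\Phi^B$ of the uniform phase $\theta_0$. Consider the event
$$
\sigma|B_s|\le\sigma^{1/2}(1+|s|)\quad\text{for all }s\in\R .
$$
It has probability $1-O(\sigma)$. On it, Lemma \ref{decay} shows that $\Phi^B\to\Phi_e$ uniformly on a complex strip around the real axis. Since $\Phi_e\not\equiv0$, it follows that $\ln|\Phi^B|\to\ln|\Phi_e|$ in $L^1(d\theta_0)$, uniformly on this event. The measure of $\{\Phi^B>0\}$ converges as well.

By Lemma \ref{small}, $\E\ln^2|W_e|\le K\ln^2(2/\sigma)$. So the complement of the event contributes $O(\sigma^{1/2}\ln(2/\sigma))$ to $\E\ln|W_e|$. The same argument applies to $U_e$. Its limit $\Phi_e-L_e\Phi_e'$ is not identically zero, because $\Phi_e$ is periodic. This proves (a).

(b) The size of $\sigma$ entered the earlier proofs only through Lemmas \ref{small} and \ref{mix}. Here $\sigma^{-1}\le\ell^{1/2}$. So the factor $\sigma^{-1}$ in Lemma \ref{small} does not affect any statement of high probability.

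The bound in Lemma \ref{mix}(ii) becomes $K\ln^2\ell$. In the proof of Theorem \ref{th1}, the martingale sums become $O(N^{1/2}\ln\ell)$ and $\sum|\ln|W_n||$ becomes $O(N\ln\ell)$. These are still $o(N)$ and $o(\ell N)$, as required.

It remains to prove Lemma \ref{mix}(iii), with the new limits. Let $\tilde W$ be the part of $W_e^S$ with $s\ge-S/2$. The signal is bounded, so $|W^S_e-\tilde W|\le K\mu^{5\eps}$. With high probability $|\tilde W|\ge\mu^\eps$, by Lemma \ref{small}. The two variables then have the same sign. Using the bound $K\ln^2\ell$ on the complement, we get
$$
\E\,\big|\ln|W^S_e|-\ln|\tilde W|\big|\to0 .
$$
Since $\sigma^2S\to\infty$, the law of the phase path after time $S/2$ has density $1+o(1)$, uniformly, with respect to the stationary law. Under the stationary law, the proof of (a) applies to $\tilde W$, because the truncation changes $\Phi^B$ by $o(1)$ on the strip. It also shows that $\E|\ln|\tilde W||$ stays bounded, so the change of density has effect $o(1)$. The variable $U_e^S$ is treated in the same way.

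(c) Put $\rho=\rho_e$ and $A=\sqrt{1+L_e^2}$. Up to a common factor and shifts of $\theta$, the functions $\Phi_e$ and $\Phi_e-L_e\Phi_e'$ are $\rho+\cos\theta$ and $\rho+A\cos\theta$. By Jensen's formula,
$$
\frac1{2\pi}\int_0^{2\pi}\ln|\rho+A\cos\theta|\,d\theta=
\begin{cases}\ln(A/2),&\rho\le A,\\[2pt] \ln\big((\rho+\sqrt{\rho^2-A^2})/2\big),&\rho\ge A .\end{cases}
$$
Subtract the same expression with $A=1$. The result is $\ln A$ for $\rho\le1$, and it is negative for $\rho\ge A$. For $1\le\rho\le A$ it is $\ln A-\ln(\rho+\sqrt{\rho^2-1})$, which has the sign of $(A+A^{-1})/2-\rho$. \epf

The function $\Phi_e$ in (c) has simple zeros exactly when $\rho_e<1$. So Melnikov's criterion implies $\chi_e^0>0$, at every frequency.

\begin{coro}\label{srb}
Consider a second order equation
$$
\ddot q=F_0(q,\dot q)+\mu\big(F_1(q,\dot q)+\cos\theta_t\big),\qquad \theta_t=\theta_0+\omega t+\sigma B_t ,
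$$
with smooth $F_0$ and $F_1$. Assume (H1), and suppose that every $\Phi_e$ has simple zeros. Let ${\mathcal U}$ be a trapping region. For every small $\sigma>0$ there is $\mu_0>0$ such that the following holds for all $0<\mu<\mu_0$. Each solution starting in ${\mathcal U}$ almost surely has a positive Lyapunov exponent, and the sample measures of every ergodic stationary measure on ${\mathcal U}\times S^1$ are SRB measures.
\end{coro}

\pf Condition (H2) holds as in the remark after Theorem \ref{th3}. By Theorem \ref{th5}, all $\chi_e$ are positive for small $\sigma$. So Theorem \ref{th2} gives the first claim.

The process $(q,\dot q,\theta)$ is a diffusion with noise field $\sigma\partial_\theta$. Brackets of this field with the drift give $\sin\theta\,\partial_{\dot q}$ and $\cos\theta\,\partial_{\dot q}$, and one more bracket with the drift gives the direction $\partial_q$. By H\"ormander's theorem, stationary measures on ${\mathcal U}\times S^1$ have densities.

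After cutting off the coefficients, we may regard the process as a smooth stochastic flow on a torus. For such a flow, Ledrappier and Young \cite{LY} proved the following: if an ergodic stationary measure has a density and a positive top exponent, then its sample measures have absolutely continuous conditional measures on unstable manifolds. This is the second claim. \epf

\noindent{\bf An example:} \ The Duffing equation
$$
\ddot q+(k_1-k_2q^2)\dot q-q+q^3=\mu\cos(\omega t+\sigma B_t)
$$
has a dissipative figure-eight at $\mu=0$, for each small $k_1>0$ and a suitable $k_2$ close to $5k_1/4$ \cite{HR}. Let $\beta$ be the unstable eigenvalue of the saddle. The Fourier transform of the kernel is analytic and not identically zero, so $\hat R\neq0$ outside a discrete set of frequencies. For these frequencies, both loops have $\rho_e=0$. If $\sigma\to0$ and $\sigma^2\ln\mu^{-1}\to\infty$, the exponent of every solution starting in a trapping region is almost surely
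$$
\Big(\frac\beta2\ln\Big(1+\frac{\omega^2}{\beta^2}\Big)+o(1)\Big)\frac1{\ln\mu^{-1}} ,
$$
in the sense of Theorem \ref{th2}(a).

\appendix

\section{Proof of (\ref{conc})}\label{app}

Let ${\mathcal L}$ be the generator of the process, and put $V=\exp(|z|^2/2\mu^2)$. For small $\mu$,
$$
{\mathcal L}V=\mu^{-2}V\big(X\cdot z+\tfrac12|z|^2+\tfrac d2\mu^2\big)\le\mu^{-2}V\big(K_0+1-\tfrac12|z|^2\big).
$$
Put $r^2=2K_0+4$. Then ${\mathcal L}V\le-\mu^{-2}V+K\mu^{-2}e^{r^2/2\mu^2}$. So a stationary measure exists. It is unique by ellipticity, and it satisfies
$$
\int V\,d\nu_\mu\le Ke^{r^2/2\mu^2}.
$$
Hence all moments of $\nu_\mu$ are bounded uniformly in $\mu$, which gives the second estimate in (\ref{conc}). Also, the ball $D=\{|z|\le2r\}$ satisfies $\nu_\mu(\R^d\setminus D)\le e^{-c/\mu^2}$. It remains to bound $\nu_\mu(D\setminus{\mathcal U})$.

The map $\varphi_1$ sends ${\mathcal U}$ into its interior. So a solution starting in ${\mathcal U}$ is in ${\mathcal U}$ at time one, unless $\sup_{t\le1}\mu|B_t|$ exceeds a fixed constant. There is therefore $c_1>0$ such that
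$$
\PP_z(z_n\notin{\mathcal U})\le ne^{-c_1/\mu^2}\qquad(z\in{\mathcal U},\ n\ge1).
$$

Next, let $h\in(0,1)$. Since ${\mathcal B}$ is dense, there is a finite subset of ${\mathcal B}$ that comes within $h$ of every point of $D$. Choose $n\ge1$ so that $\varphi_n$ sends this subset into the interior of ${\mathcal U}$. For $z\in D$, let $z'$ be a nearest point of the subset. The path
$$
\varphi_tz'+\max(1-t,0)\,(z-z'),\qquad 0\le t\le n,
$$
starts at $z$ and ends in the interior of ${\mathcal U}$. Its Freidlin--Wentzell action is at most $Kh^2$, with $K$ independent of $h$. Take $h$ so small that $Kh^2<c_1/4$. The large deviation lower bound \cite{FW}, which is uniform on compact sets of initial points, gives for small $\mu$
$$
\PP_z(z_n\in{\mathcal U})\ge e^{-c_1/2\mu^2}\qquad(z\in D).
$$
For the stationary process, the events $\{z_0\notin{\mathcal U},\ z_n\in{\mathcal U}\}$ and $\{z_0\in{\mathcal U},\ z_n\notin{\mathcal U}\}$ have the same probability. Therefore
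$$
\nu_\mu(D\setminus{\mathcal U})\,e^{-c_1/2\mu^2}\le ne^{-c_1/\mu^2}.
$$
This proves the first estimate in (\ref{conc}). \hfill$\square$

\end{document}
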